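# Conformal vectors in rational vertex algebras

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction

§ 0. Conventions and recollections

§ 1. Changing the circumference

§ 2. Weierstrass

§ 3. Virasoro

§ 4. A vertex algebra without a conformal vector

References

## Introduction

We show that for rational, $C_2$-cofinite vertex algebras the Virasoro axiom follows from the other axioms.

**I.0.** Let $V=\oplus_{i\geq0}V_i$ be a $\mathbb Z_{\geq0}$-graded vertex algebra over $\mathbb C$, with translation operator $\partial$ and grading operator $H$. A *conformal vector* is an element $\omega\in V_2$ whose modes $L_n=\omega_{(n+1)}$ satisfy the Virasoro relations, with

$$L_{-1}=\partial,\qquad L_0=H.$$

The main theorems on rational vertex algebras, such as modular invariance [Z] and modularity of the tensor category [H2], assume that $\omega$ is given. Their other two hypotheses do not involve it. Namely, $V$ is *rational* if its $\mathbb Z_{\geq0}$-graded modules are completely reducible, and *$C_2$-cofinite* if the Poisson algebra $R_V=V/V_{(-2)}V$ is finite dimensional.

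This raises the following problem. *Does a rational, $C_2$-cofinite vertex algebra always have a conformal vector?* In physical terms, must a rational chiral theory have a stress tensor? To our knowledge this was open, even for algebras with Möbius symmetry (the quasi-vertex operator algebras of [FHL]).

**I.1.** The answer is affirmative. No Möbius symmetry is needed, and $C_2$-cofiniteness can be relaxed to the condition

(F) *$R_V$ is a finitely generated algebra and $R_V/\{R_V,R_V\}$ is finite dimensional.*

By [ES], (F) holds when $R_V$ is finitely generated and its spectrum has finitely many symplectic leaves, that is, when $V$ is quasi-lisse in the sense of [AK].

**Theorem I.1.** *A simple rational $\mathbb Z_{\geq0}$-graded vertex algebra satisfying* (F) *has a conformal vector.*

Thus covariance under translations and dilations implies covariance under all changes of coordinate. Some consequences are collected in 3.8.

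**I.2.** The proof has two steps. A graded $V$-module may be thought of as living on a cylinder. Its bottom component is a module over Zhu's algebra $A=A(V)$. In § 1 we change the circumference of the cylinder infinitesimally and obtain an algebra $\hat A$ over $\Lambda=\mathbb C[\epsilon]/(\epsilon^2)$, with $\hat A/\epsilon\hat A=A$. In the absence of $\omega$ there is no evident reason for $\hat A$ to be flat. We show that this is the only obstruction.

**Theorem I.2.** *Let $V$ be simple and rational, with $\dim V_0<\infty$. If the $A$-module $V_0$ lifts to an $\hat A$-module which is free over $\Lambda$, then $V$ has a conformal vector.*

This is proved in § 3, without using (F).

**Theorem I.3.** *If $V$ is rational and satisfies* (F), *then $\hat A\cong A\otimes\Lambda$.*

This is Theorem 2.6. The genus one coinvariants of $V$ form a coherent sheaf on the plane of Weierstrass coefficients $(g_2,g_3)$. Graded traces give functionals on this sheaf along one curve only, the curve of lattices having the period $2\pi i$. But this curve is Zariski dense. So the traces bound the generic rank from below, and this bound forces flatness.

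**I.3.** Rationality cannot be omitted.

**Theorem I.4.** *There is a simple $C_2$-cofinite $\mathbb Z_{\geq0}$-graded vertex algebra with $V_0=\mathbb C\mathbf 1$ in which $\partial$ is not of the form $u_{(0)}$.*

See § 4. We do not know whether (F) can be omitted from Theorem I.1. We also do not treat the parallel question for operator algebras, whether a completely rational Möbius covariant net [KLM] is diffeomorphism covariant.

**I.4.** Let us indicate what is borrowed. The bracket operations of 1.1, the module of coinvariants and the trace identity 2.3 are due to Zhu [Z]. We repeat the short arguments to make clear that they do not use $\omega$. The use of (F) in 2.2 follows [AK]. The construction 1.2 is a form of the change of variable in [H1] and [Li2], and Lemma 3.6 is a version of the Lüscher–Mack argument.

The example of § 4 is modelled on the derivatives of the $U(1)$ current, the standard Möbius covariant theories without a stress tensor, cf. [GLW], [CW]. Simple vertex algebras which come without a conformal vector also appear in the recent work of Dong, Gao, Ren and Zhu [DGRZ], attached to points of an associated variety. Their main theorem is used in 3.8.

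## § 0. Conventions and Recollections

**0.0.** The ground field is $\mathbb C$. We write $M((w,z))$ for $M[[w,z]][w^{-1},z^{-1}]$. The symbol $\triangle$ ends a proof.

**0.1.** Vertex algebras are defined by the vacuum, translation covariance and locality axioms, see [K]. In § 1 we need a $\mathbb Z$-graded one, so let $U=\oplus_{i\in\mathbb Z}U_i$ be $\mathbb Z$-graded. The weight of a homogeneous $a$ is denoted by $\Delta_a$, and formulas involving $\Delta_a$ are extended by linearity. We have

$$[\partial,Y(a,z)]=Y(\partial a,z)=\partial_zY(a,z),\qquad [H,Y(a,z)]=(z\partial_z+\Delta_a)Y(a,z),\tag{0.1.1}$$

$$Y(a,z)b=e^{z\partial}Y(b,-z)a.\tag{0.1.2}$$

**0.2.** A *$U$-module* is a space $M$ with a linear map $a\mapsto Y_M(a,z)=\sum a_{(n)}z^{-n-1}\in \operatorname{Hom}(M,M((z)))$ such that $Y_M(\mathbf 1,z)=\operatorname{Id}$ and

$$\sum_{j\geq0}\binom mj(a_{(n+j)}b)_{(m+l-j)}=\sum_{j\geq0}(-1)^j\binom nj\bigl\{a_{(m+n-j)}b_{(l+j)}-(-1)^nb_{(n+l-j)}a_{(m+j)}\bigr\}.\tag{0.2.1}$$

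Identity (0.2.1) is equivalent to the following two conditions, cf. [Li1]:

$$(w-z)^N[Y_M(a,w),Y_M(b,z)]=0\quad\text{for }N\gg0,\tag{0.2.2}$$

$$Y_M(a,z+t)Y_M(b,z)=Y_M(Y(a,t)b,z).\tag{0.2.3}$$

The left hand side of (0.2.3) is understood as follows. By (0.2.2), the product $(w-z)^NY_M(a,w)Y_M(b,z)$ maps $M$ to $M((w,z))$. We put $w=z+t$ in it, expand in nonnegative powers of $t$, and divide by $t^N$.

Put $a_n=a_{(n+\Delta_a-1)}$ and $o(a)=a_0$. A *graded module* is a module $M=\oplus_{n\geq0}M(n)$ with $a_mM(n)\subset M(n-m)$. We call it *tight* if it is generated by $M(0)$ and every nonzero graded submodule meets $M(0)$ nontrivially.

**0.3. Zhu's algebra.** Set

$$a*b=\operatorname{Res}_t\frac{(1+t)^{\Delta_a}}{t}Y(a,t)b,\qquad a\circ b=\operatorname{Res}_t\frac{(1+t)^{\Delta_a}}{t^2}Y(a,t)b,$$

and let $A(U)$ be the quotient of $U$ by the span of all $a\circ b$. We shall use the following theorem of Zhu, [Z], [DLM1]. For vertex algebras with a grading only, see [DK], § 2, especially Theorem 2.30.

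*The operation $*$ makes $A(U)$ an associative algebra with unit, in which*

$$a*b-b*a=\operatorname{Res}_t(1+t)^{\Delta_a-1}Y(a,t)b.\tag{0.3.1}$$

*For a graded module $M$, the operators $o(a)$ make $M(0)$ an $A(U)$-module. The functor $M\mapsto M(0)$ is an equivalence between tight modules and $A(U)$-modules.*

**0.4.** From now on $V$ is $\mathbb Z_{\geq0}$-graded and $A=A(V)$. Rationality means that every graded module is a direct sum of simple graded submodules. Equivalently, every graded submodule has a graded complement. It suffices to have any complement, since the degree zero part of a projection onto a graded submodule is again such a projection.

If $V$ is rational, then a graded module generated by $M(0)$ is tight. Indeed, a graded complement to a submodule missing $M(0)$ contains $M(0)$. In particular $V$ itself is tight.

Put $C_2(V)=V_{(-2)}V$. The product and the bracket of $R_V=V/C_2(V)$ are induced by $_{(-1)}$ and $_{(0)}$. Note that $\partial V\subset C_2(V)$.

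**0.5. Lemma.** *Let $V$ be rational, with $R_V$ finitely generated.*

(a) *$A$ is a finite product of matrix algebras over $\mathbb C$.*

(b) *If $M$ is tight and $\dim M(0)<\infty$, then all $M(n)$ are finite dimensional. This applies to $M=V$.*

*Proof.* (a) By 0.3 and rationality, every $A$-module is semisimple. The weight filtration on $A$ has a quotient of $R_V$ as its associated graded space, so $A$ has countable dimension. The only division algebra of countable dimension over $\mathbb C$ is $\mathbb C$. This gives (a).

(b) Choose a finite homogeneous set $S\subset V$ whose image generates $R_V$. Let $M^p$ be the span of all vectors

$$a^1_{n_1}\cdots a^k_{n_k}v,\qquad v\in M(0),\quad \textstyle\sum_i\Delta_{a^i}\leq p.$$

A commutator $[a_m,b_n]$ is a sum of modes of vectors of weight less than $\Delta_a+\Delta_b$. So the factors may be permuted modulo $M^{p-1}$.

On a given vector, a mode of $a_{(-j)}b$ acts as a finite sum of products of a mode of $a$ and a mode of $b$. For $j=2$ this shows that a word with some $a^i\in C_2(V)$ lies in $M^{p-1}$. For $j=1$ it shows that we may take all $a^i$ in $S$.

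Modes $a_n$ with $n>0$ kill $M(0)$, and the modes $a_0$ preserve it. By induction on $p$, the module $M$ is spanned by the words with $a^i\in S$ and all $n_i<0$. There are finitely many such products of modes of each degree.

Finally, $V_0=A\cdot\mathbf 1$ is finite dimensional. $\triangle$

## § 1. Changing the Circumference

**1.1.** Following [Z], put

$$Y[a,z]=\sum_n a_{[n]}z^{-n-1}=e^{z\Delta_a}Y(a,e^z-1).\tag{1.1.1}$$

These fields define a second vertex algebra structure on $V$, with the same vacuum and with translation operator $D=\partial+H$. Indeed, the vacuum axiom is clear. Locality holds because $e^z-e^w$ is $z-w$ times a unit. The identity $[D,Y[a,z]]=\partial_zY[a,z]$ follows from (0.1.1).

Note that

$$a_{[n]}b=a_{(n)}b+(\text{terms of smaller weight}).\tag{1.1.2}$$

**1.2.** Let $\Lambda=\mathbb C[\epsilon]/(\epsilon^2)$ and $\mu=1+\epsilon$. Set

$$\mathcal V=V\otimes\Lambda[x,x^{-1}],\qquad \ell(t)=\log(1+t/x),$$

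and define $\Lambda$-bilinear operations on $\mathcal V$ by

$$\mathcal Y(x^ma,t)\,x^nb=(x+t)^m\,x^n\;Y[a,\mu\ell(t)]\,b\qquad(a,b\in V).\tag{1.2.1}$$

The substitution makes sense because $\mu\ell(t)$ is $t$ times a unit of $\Lambda[x,x^{-1}][[t]]$. We give $x^ma$ the weight $-m$, whatever the weight of $a$ in $V$.

**1.2.1. Lemma.** *$\mathcal V$ is a $\mathbb Z$-graded vertex algebra, with vacuum $\mathbf 1$ and translation operator $\hat\partial=\partial_x+\mu x^{-1}D$.*

*Proof.* The vacuum axiom is clear. The right hand side of (1.2.1) is homogeneous of degree $m+n$ in $(x,t)$, which gives the grading.

The operators $\mathcal Y(u,t)$ are $\Lambda[x,x^{-1}]$-linear, and $\mu\ell(t)-\mu\ell(t')$ is $t-t'$ times a unit. So their locality follows from that of the fields (1.1.1).

Write $Y'[a,z]=\partial_zY[a,z]$. Then

$$[\hat\partial,Y[a,\mu\ell(t)]]=\Bigl\{\mu\Bigl(\frac1{x+t}-\frac1x\Bigr)+\frac\mu x\Bigr\}Y'[a,\mu\ell(t)]=\partial_tY[a,\mu\ell(t)].$$

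Since also $\partial_x(x+t)^m=\partial_t(x+t)^m$, translation covariance follows. $\triangle$

**1.3.** Define a weight preserving map $\iota:V\to\mathcal V$ by $\iota(a)=x^{-\Delta_a}a$. We have $a_{(k)}b=x^{\Delta_a+\Delta_b-k-1}\iota(a_{(k)}b)$. Hence (1.1.1) and (1.2.1) give

$$\mathcal Y(\iota a,t)\,\iota b=(1+t/x)^{\epsilon\Delta_a}\sum_k\iota(a_{(k)}b)\,\bigl\{x(1+t/x)^\mu-x\bigr\}^{-k-1}.$$

The expression in braces equals $t+\epsilon(x+t)\ell(t)$. Therefore

$$\mathcal Y(\iota a,t)\,\iota b=\Bigl\{1+\epsilon\,\ell(t)\bigl((x+t)\partial_t+\Delta_a\bigr)\Bigr\}\,\iota(Y(a,t)b).\tag{1.3.1}$$

In particular, $\iota$ induces a morphism of graded vertex algebras $V\to\mathcal V/\epsilon\mathcal V$.

**1.4.** Write $x$ for $x\mathbf 1$. The field $\mathcal Y(x,t)$ is multiplication by $x+t$. Hence $x*u=xu$, and $x$ is central in $A(\mathcal V)$ by (0.3.1). Define a $\Lambda$-algebra

$$\hat A=A(\mathcal V)/(x-1).$$

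Put

$$p(z)=\frac{e^z}{(e^z-1)^2}.$$

**1.4.1. Lemma.** (a) *$\hat A$ is the quotient of $V\otimes\Lambda$ by the $\Lambda$-span of the elements $\operatorname{Res}_z\,p(z/\mu)Y[a,z]b$, where $a,b\in V$.*

(b) *In $\hat A$ we have $a*b-b*a=\mu^{-1}a_{[0]}b$.*

(c) *$\hat A/\epsilon\hat A=A$ as algebras.*

*Proof.* Compute $(x^ma)\circ(x^nb)$ in $\mathcal V$ and put $x=1$. The factor $(1+t)^{-m}$ coming from the weight cancels $(x+t)^m$, and we are left with

$$\operatorname{Res}_t\,t^{-2}\,Y[a,\mu\log(1+t)]\,b.\tag{1.4.1}$$

The substitution $t=e^{z/\mu}-1$ turns this into $\mu^{-1}\operatorname{Res}_z\,p(z/\mu)Y[a,z]b$. This proves (a).

The same substitution in (0.3.1) proves (b), since $a$ has weight $0$ in $\mathcal V$.

Finally, $Y[a,\log(1+t)]=(1+t)^{\Delta_a}Y(a,t)$. So modulo $\epsilon$ the element (1.4.1) is the product $a\circ b$ of $V$, and likewise for $*$. This proves (c). $\triangle$

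## § 2. Weierstrass

In this section $V$ is rational and satisfies (F). Let $s$ be the number of simple factors of $A$.

**2.1.** Let $B=\mathbb C[g_2,g_3]$, and let

$$\wp(z)=z^{-2}+\frac{g_2}{20}z^2+\frac{g_3}{28}z^4+\cdots\ \in B((z))$$

be the Weierstrass series. Let $Q$ be the quotient of $V\otimes B$ by the $B$-span of the elements

$$a_{[0]}b,\qquad \operatorname{Res}_z\wp(z)Y[a,z]b\qquad(a,b\in V).\tag{2.1.1}$$

We need two classical facts, see [Si], Chapter I. Let $E_4=1+240q+\cdots$ and $E_6=1-504q+\cdots$ be the Eisenstein series.

First, they are algebraically independent. Thus the homomorphism

$$B\to\mathbb C[[q]],\qquad g_2\mapsto E_4/12,\quad g_3\mapsto -E_6/216\tag{2.1.2}$$

is injective.

Second, this homomorphism takes $\wp(z)$ to

$$\frac1{12}+p(z)+\sum_{m\geq1}\frac{mq^m}{1-q^m}\bigl(e^{mz}+e^{-mz}-2\bigr).\tag{2.1.3}$$

**2.2. Lemma.** *$Q$ is a finitely generated $B$-module.*

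*Proof.* By (F), the subspace $C_2(V)+V_{(0)}V$ has a finite dimensional graded complement in $V$. By (1.1.2), the elements (2.1.1) are equal to $a_{(0)}b$ and $a_{(-2)}b$ modulo $B$-multiples of vectors of smaller weight. By induction on the weight, the complement generates $Q$. $\triangle$

**2.3.** Let $M$ be a graded module with finite dimensional components. For an operator $P$ of degree zero put

$$\langle P\rangle=\sum_{n\geq0}q^n\operatorname{tr}_{M(n)}P,$$

and let $Z_M(a)=\langle o(a)\rangle$.

**Lemma.** *The map $Z_M$ extends to a $B$-linear map $Q\to\mathbb C[[q]]$, where $B$ acts through* (2.1.2).

*Proof.* The commutator formula, which is (0.2.1) with $n=0$, gives

$$[a_m,b_{-m}]=o\bigl(\operatorname{Res}_t(1+t)^{m+\Delta_a-1}Y(a,t)b\bigr)=o\bigl(\operatorname{Res}_z\,e^{mz}Y[a,z]b\bigr).\tag{2.3.1}$$

Taking $m=0$ we get $Z_M(a_{[0]}b)=0$.

Identity (0.2.1) with $(m,n,l)=(\Delta_a,-2,\Delta_b)$ reads

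$$o(a\circ b)=\sum_{m\geq1}m\,(a_{-m}b_m-b_{-m}a_m).\tag{2.3.2}$$

By cyclicity of the trace, $\langle a_{-m}b_m\rangle=q^m\langle b_ma_{-m}\rangle$, and similarly with $a$ and $b$ exchanged. Hence

$$\langle a_{-m}b_m\rangle=-\frac{q^m}{1-q^m}\langle[a_{-m},b_m]\rangle,\qquad \langle b_{-m}a_m\rangle=\frac{q^m}{1-q^m}\langle[a_m,b_{-m}]\rangle.$$

Insert this into the trace of (2.3.2), and use (2.3.1) and $a\circ b=\operatorname{Res}_z\,p(z)Y[a,z]b$. We get

$$\operatorname{Res}_z\Bigl\{p(z)+\sum_{m\geq1}\frac{mq^m}{1-q^m}(e^{mz}+e^{-mz})\Bigr\}Z_M(Y[a,z]b)=0.$$

The series in braces differs from (2.1.3) by a term independent of $z$. That term contributes a multiple of $Z_M(a_{[0]}b)=0$. $\triangle$

**2.4. Corollary.** *The generic rank of $Q$ is at least $s$.*

*Proof.* Let $M_1,\ldots,M_s$ be the tight modules attached to the simple $A$-modules. Their components are finite dimensional by 0.5. Choose $v_1,\ldots,v_s\in V$ with $\operatorname{tr}_{M_i(0)}o(v_j)=\delta_{ij}$. The matrix $(Z_{M_i}(v_j))$ is the identity modulo $q$, so

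$$\dim_{\mathbb C((q))}Q\otimes_B\mathbb C((q))\geq s.$$

Since (2.1.2) is injective, this dimension is the generic rank. $\triangle$

**2.5.** Consider the homomorphism

$$B\to\Lambda,\qquad g_2\mapsto\mu^{-4}/12,\quad g_3\mapsto-\mu^{-6}/216.\tag{2.5.1}$$

It is a tangent vector to the locus of nodal cubics at the point $\mathfrak m=(g_2-\tfrac1{12},\,g_3+\tfrac1{216})$. By (2.1.3) at $q=0$ and the homogeneity of $\wp$, it takes $\wp(z)$ to $\mu^{-2}\bigl(\tfrac1{12}+p(z/\mu)\bigr)$. So Lemma 1.4.1 gives

$$Q\otimes_B\Lambda=\hat A/[\hat A,\hat A],\qquad Q/\mathfrak mQ=A/[A,A].\tag{2.5.2}$$

Here $[\ ,\ ]$ denotes the linear span of commutators.

**2.6. Theorem.** *There is an isomorphism of $\Lambda$-algebras $A\otimes\Lambda\cong\hat A$ which is the identity modulo $\epsilon$.*

*Proof.* By (2.5.2) and 0.5, $\dim Q/\mathfrak mQ=s$. By 2.2 and Nakayama's lemma, there is a surjection $B_{\mathfrak m}^s\to Q_{\mathfrak m}$. Its kernel is torsion free, and it has rank zero by 2.4. So $Q_{\mathfrak m}$ is free of rank $s$, and (2.5.2) gives

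$$\dim_{\mathbb C}\hat A/[\hat A,\hat A]=2s.\tag{2.6.1}$$

The ideal $\epsilon\hat A$ has square zero and is a quotient of $A$ as a vector space. Thus $\hat A$ is finite dimensional, and by Wedderburn's theorem the projection $\hat A\to A$ has a section which is a morphism of algebras.

As $\epsilon$ is central, this section extends to a surjection $A\otimes\Lambda\to\hat A$. Its kernel is $\epsilon J$ for an ideal $J\subset A$. If $J$ consists of $r$ simple factors, then the left hand side of (2.6.1) equals $2s-r$. Hence $J=0$. $\triangle$

## § 3. Virasoro

**3.1.** Let us call a *cochain* a linear map $a\mapsto\Psi(a,z)\in\operatorname{Hom}(V,V((z)))$ such that $\Psi(\mathbf 1,z)=0$ and, for all $a,b\in V$ and $N\gg0$,

$$(w-z)^N\bigl\{[Y(a,w),\Psi(b,z)]+[\Psi(a,w),Y(b,z)]\bigr\}=0.\tag{3.1.1}$$

It has *degree $d$* if the coefficient of $z^{-n-1}$ in $\Psi(a,z)$ raises weights by $\Delta_a-n-1+d$. Put

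$$\delta\Psi(a,b)=\bigl\{Y(a,z+t)\Psi(b,z)+\Psi(a,z+t)Y(b,z)\bigr\}-\Psi(Y(a,t)b,z).\tag{3.1.2}$$

The sum in braces is understood as in 0.2, which is possible by (3.1.1).

Conditions (3.1.1) and $\delta\Psi=0$ are the linearizations of (0.2.2) and (0.2.3). Therefore, *if $\Psi$ is a cochain with $\delta\Psi=0$, then $Y+\epsilon\Psi$ is a $V$-module structure on $V\otimes\Lambda$.*

Define

$$\tau\Psi(a,z)=\partial_z\Psi(a,z)-[\partial,\Psi(a,z)].$$

The derivation $\partial_w+\partial_z-\operatorname{ad}\partial$ kills $Y(a,w)$, $Y(b,z)$ and $w-z$. Applying it to (3.1.1) and (3.1.2), we see that $\tau\Psi$ is a cochain and that

$$\delta(\tau\Psi)(a,b)=(\partial_z-\operatorname{ad}\partial)\,\delta\Psi(a,b),\tag{3.1.3}$$

where $\partial_z$ is taken at fixed $t$. The operation $\tau$ raises the degree by one.

**3.2.** For $f\in\mathbb C[z,z^{-1}]$ define a cochain

$$K_f(a,z)=f(z)Y(\partial a,z)+f'(z)Y(Ha,z).$$

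From (0.2.3) and (0.1.1) we get

$$\delta K_f(a,b)=\Bigl\{\bigl(f(z+t)-f(z)-tf'(z)\bigr)\partial_t+\Delta_a\bigl(f'(z+t)-f'(z)\bigr)\Bigr\}Y(Y(a,t)b,z).\tag{3.2.1}$$

The cochain $K_{1/z}$ has degree $2$.

In 3.3–3.6 we assume the hypotheses of Theorem I.2.

**3.3. Lemma.** *There is a cochain $\Psi$ of degree $0$ such that*

$$\delta\Psi(a,b)=\log(1+t/z)\bigl\{(z+t)\partial_t+\Delta_a\bigr\}Y(Y(a,t)b,z).\tag{3.3.1}$$

*Proof.* Regard the given lift of $V_0$ as an $A(\mathcal V)$-module on which $x$ acts as $1$. Let $M$ be the corresponding tight $\mathcal V$-module, see 0.3.

We have $x_{(n)}\mathcal V=0$ for $n\geq0$. So the modes of $x$ are homogeneous endomorphisms of the module $M$. Those which lower the degree kill $M(0)$, and hence $M$. Those which raise the degree have an image missing $M(0)$, so they vanish too. The remaining mode $o(x)=x_{(-2)}$ is the identity on $M(0)$, and hence on $M$. Thus $Y_M(x,z)=z$. Since $x_{(-1)}u=xu$, it follows that

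$$Y_M(x^mu,z)=z^mY_M(u,z)\qquad(u\in\mathcal V,\ m\in\mathbb Z).\tag{3.3.2}$$

The field of $\epsilon\mathbf 1$ is constant and central. It makes $M$ a $\Lambda$-module, and $Y_M$ is $\Lambda$-bilinear.

By 1.3, $M/\epsilon M$ is a graded $V$-module. Its bottom component is the $A$-module $V_0$, which generates it by (3.3.2). By 0.4 it is tight, so $M/\epsilon M\cong V$ by 0.3.

Multiplication by $\epsilon$ is a surjection of graded $V$-modules $M/\epsilon M\to\epsilon M$. It is injective in degree $0$, because $M(0)$ is free over $\Lambda$. By tightness it is an isomorphism. So we may identify $M$ with $V\otimes\Lambda$ as a graded $\Lambda$-module, in such a way that

$$Y_M(\iota a,z)=Y(a,z)+\epsilon\Psi(a,z).$$

Condition (0.2.2) for $M$ shows that $\Psi$ is a cochain, and its degree is $0$. In view of (1.3.1) and (3.3.2), the coefficient of $\epsilon$ in (0.2.3) for $\iota a,\iota b$ is (3.3.1). $\triangle$

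**3.4. Lemma.** *There is a linear operator $X$ on $V$, raising weights by $2$, such that*

$$[X,Y(a,z)]=z^{-1}Y(\partial a,z)-z^{-2}Y(Ha,z)-\tau^2\Psi(a,z).\tag{3.4.1}$$

*Proof.* The operator $\partial_z-\operatorname{ad}\partial$ kills $Y(Y(a,t)b,z)$. So by (3.1.3), to compute $\delta(\tau^2\Psi)$ we differentiate the coefficients in (3.3.1) twice with respect to $z$. We have

$$\partial_z^2\bigl\{(z+t)\log(1+t/z)\bigr\}=\frac1{z+t}-\frac1z+\frac t{z^2},\qquad \partial_z^2\log(1+t/z)=\frac1{z^2}-\frac1{(z+t)^2}.$$

These are the coefficients in (3.2.1) for $f=1/z$. Therefore $\Theta=K_{1/z}-\tau^2\Psi$ is a cochain of degree $2$ with $\delta\Theta=0$.

By 3.1, the fields $Y+\epsilon\Theta$ make $E=V\oplus\epsilon V$ a $V$-module. It is graded by $E(n)=V_{n-2}\oplus\epsilon V_n$. By rationality the submodule $\epsilon V$ has a graded complement. This complement has the form $\{v+\epsilon Xv\}$, where $X$ raises weights by $2$. Its stability under $Y+\epsilon\Theta$ means that $\Theta(a,z)=[X,Y(a,z)]$. $\triangle$

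**3.5. Lemma.** *The vector $\omega=X\mathbf 1\in V_2$ satisfies $\omega_{(0)}=\partial$ and $\omega_{(1)}=H$.*

*Proof.* For every cochain $\Phi$ we have

$$e^{-z\partial}\,\tau\Phi(a,z)\mathbf 1=\partial_z\bigl(e^{-z\partial}\Phi(a,z)\mathbf 1\bigr).$$

Apply (3.4.1) to $\mathbf 1$, multiply by $e^{-z\partial}$, and use (0.1.2). This gives

$$e^{-z\partial}Xe^{z\partial}a-Y(\omega,-z)a=\frac{\partial a}{z}-\frac{Ha}{z^2}-\partial_z^2\bigl(e^{-z\partial}\Psi(a,z)\mathbf 1\bigr).$$

The first term on the left is a power series in $z$. The second derivative of a Laurent series contains neither $z^{-1}$ nor $z^{-2}$. Comparing the coefficients of these two powers, we get $\omega_{(0)}a=\partial a$ and $\omega_{(1)}a=Ha$. $\triangle$

**3.6. Lemma.** *The modes of $\omega$ satisfy the Virasoro relations.*

*Proof.* We know that $\omega_{(0)}\omega=\partial\omega$ and $\omega_{(1)}\omega=2\omega$. Also $\omega_{(n)}\omega=0$ for $n\geq4$, by weight. Put $v=\omega_{(3)}\omega\in V_0$. By (0.1.2), $\omega_{(2)}\omega=\frac12\partial v$. The commutator formula gives

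$$[\omega_{(m)},\omega_{(0)}]=m\,\omega_{(m-1)}-\frac{m(m-1)(m-2)}{12}\,v_{(m-3)}.$$

Since $\omega_{(0)}=\partial$, the left hand side equals $m\,\omega_{(m-1)}$. Hence $v_{(n)}=0$ for all $n\geq0$.

It follows that $v_{(-1)}$ commutes with all modes, and in particular with $\partial=\omega_{(0)}$. It has an eigenvector in the finite dimensional space $V_0$. The corresponding eigenspace in $V$ is a nonzero graded ideal, so it is all of $V$.

Thus $v=\frac c2\mathbf 1$ for some $c\in\mathbb C$, and $\omega_{(2)}\omega=0$. These are the Virasoro relations with central charge $c$. $\triangle$

**3.7.** Lemmas 3.5 and 3.6 prove Theorem I.2.

Now let $V$ be as in Theorem I.1. Then $\dim V_0<\infty$ by 0.5. By Theorem 2.6, $V_0\otimes\Lambda$ is an $\hat A$-module which lifts $V_0$ and is free over $\Lambda$. So Theorem I.2 applies, and Theorem I.1 is proved. $\triangle$

**3.8. Corollary.** *Let $V$ be as in Theorem* I.1, *with $V_0=\mathbb C\mathbf 1$.*

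(a) *$V$ is a $C_2$-cofinite vertex operator algebra, and every $V$-module, graded or not, is completely reducible.*

(b) *Its central charge is a rational number, and the trace functions of its simple modules span a representation of $SL_2(\mathbb Z)$.*

(c) *If $V$ is isomorphic to its contragredient, then its modules of finite length form a modular tensor category.*

*Proof.* By Theorem I.1 and 0.5, $V$ is a simple rational vertex operator algebra of CFT type with $\dim A<\infty$. It is finitely strongly generated, since $R_V$ is finitely generated.

By [DGRZ], Theorem 1, a simple finitely strongly generated vertex operator algebra of CFT type with finite dimensional Zhu algebra is $C_2$-cofinite. For simple, rational, $C_2$-cofinite vertex operator algebras of CFT type, the rest of (a) is proved in [ABD], (b) in [Z] and [DLM2], and (c) in [H2]. $\triangle$

## § 4. A Vertex Algebra without a Conformal Vector

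**4.1.** Let $F$ be the exterior algebra on generators $e_0,e_1,\ldots$, where $e_i$ has weight $i+\frac32$. Define an odd field $\psi(z)=\sum\psi_{(n)}z^{-n-1}$ by

$$\psi_{(-1-i)}=e_i,\qquad \psi_{(0)}=\psi_{(1)}=0,\qquad \psi_{(i+2)}=\binom{i+2}{2}\frac{\partial}{\partial e_i}\qquad(i\geq0).$$

Its modes have the anticommutators $\binom m2\delta_{m+n,1}$. So it is local, and it generates a vertex superalgebra structure on $F$, with $\partial e_i=(i+1)e_{i+1}$. Up to a scalar, $\psi$ is the derivative of a free fermion.

Let $V$ be the even part of $F$. It is $\mathbb Z_{\geq0}$-graded, with $V_0=\mathbb C\mathbf 1$ and $V_1=V_2=V_3=0$.

If $u_{(0)}=\partial$, then the component of $u$ of weight $2$ has the same property. As $V_2=0$ and $\partial\neq0$, there is no such $u$. So Theorem I.4 follows from the next two lemmas.

**4.2. Lemma.** *$V$ is simple.*

*Proof.* Let $I$ be an ideal and $0\neq v\in I$. The series $(w-z)^3\psi(w)\psi(z)v$ lies in $V((w,z))$. By (0.2.3), its expansion at $w=z+t$ has coefficients in $I$. This substitution is injective on $(V/I)((w,z))$, and multiplication by $w-z$ is injective on $(V/I)((w))((z))$. Hence all the operators $\psi_{(m)}\psi_{(n)}$ preserve $I$.

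Using them we can remove, two at a time, the letters of a longest monomial of $v$. This gives a nonzero multiple of $\mathbf 1$. $\triangle$

**4.3. Lemma.** *$V$ is $C_2$-cofinite.*

*Proof.* Let $y_m$ be the class of $e_0e_m$ in $R_V$. Since $\partial V\subset C_2(V)$, the class of $e_ie_j$ is

$$(-1)^i\binom{i+j}{i}\,y_{i+j}.\tag{4.3.1}$$

A $_{(-1)}$-product of quadratic elements differs from their exterior product by shorter monomials. So the $y_m$ generate $R_V$. Moreover the exterior product of $e_0e_k$ and $e_0e_m$ is zero, so $y_ky_m$ is a multiple of $y_{k+m+3}$. Thus $R_V$ is spanned by $1$ and the $y_m$. It remains to show that $y_m=0$ for large $m$.

The constant term of $:\!\psi'(z)\psi(z)\!:$ is

$$(e_1e_0)_{(-1)}=e_1e_0+\sum_{i\geq0}d_i\,e_{i+4}\frac{\partial}{\partial e_i},\qquad d_i=(2i+7)\binom{i+2}{2}.$$

Apply this operator to $\partial(e_0e_k)=e_1e_k+(k+1)e_0e_{k+1}$. The result lies in $C_2(V)$, and its quartic part vanishes. By (4.3.1),

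$$\Bigl\{-d_1\binom{k+5}{5}-(k+5)d_k+(k+1)d_0\binom{k+5}{4}+(k+1)d_{k+1}\Bigr\}\,y_{k+5}=0.$$

Since $d_0=7$ and $d_1=27$, the coefficient is a polynomial in $k$ with leading term

$$\Bigl(-\frac{27}{120}+\frac7{24}\Bigr)k^5=\frac{k^5}{15}.$$

Hence $y_m=0$ for all large $m$. $\triangle$

## References

[ABD] T. Abe, G. Buhl, C. Dong, Rationality, regularity, and $C_2$-cofiniteness, *Trans. Amer. Math. Soc.* **356** (2004).

[AK] T. Arakawa, K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, in: *Lie groups, geometry, and representation theory*, Progr. Math. **326**, Birkhäuser, 2018.

[CW] S. Carpi, M. Weiner, On the uniqueness of diffeomorphism symmetry in conformal field theory, *Comm. Math. Phys.* **258** (2005).

[DGRZ] C. Dong, X. Gao, L. Ren, Y. Zhu, Zhu's algebra and $C_2$-cofiniteness of vertex operator algebras, arXiv:2612.50767.

[DK] A. De Sole, V. Kac, Finite vs affine W-algebras, *Japan. J. Math.* **1** (2006).

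[DLM1] C. Dong, H. Li, G. Mason, Twisted representations of vertex operator algebras, *Math. Ann.* **310** (1998).

[DLM2] C. Dong, H. Li, G. Mason, Modular-invariance of trace functions in orbifold theory and generalized Moonshine, *Comm. Math. Phys.* **214** (2000).

[ES] P. Etingof, T. Schedler, Poisson traces and D-modules on Poisson varieties, *Geom. Funct. Anal.* **20** (2010).

[FHL] I. Frenkel, Y.-Z. Huang, J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, *Mem. Amer. Math. Soc.* **104** (1993).

[GLW] D. Guido, R. Longo, H.-W. Wiesbrock, Extensions of conformal nets and superselection structures, *Comm. Math. Phys.* **192** (1998).

[H1] Y.-Z. Huang, Differential equations, duality and modular invariance, *Commun. Contemp. Math.* **7** (2005).

[H2] Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, *Commun. Contemp. Math.* **10** (2008).

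[K] V. Kac, *Vertex algebras for beginners*, second edition, University Lecture Series **10**, American Mathematical Society, 1998.

[KLM] Y. Kawahigashi, R. Longo, M. Müger, Multi-interval subfactors and modularity of representations in conformal field theory, *Comm. Math. Phys.* **219** (2001).

[Li1] H. Li, Local systems of vertex operators, vertex superalgebras and modules, *J. Pure Appl. Algebra* **109** (1996).

[Li2] H. Li, $\phi$-coordinated quasi modules for quantum vertex algebras, *Comm. Math. Phys.* **308** (2011).

[Si] J. Silverman, *Advanced topics in the arithmetic of elliptic curves*, Graduate Texts in Math. **151**, Springer, 1994.

[Z] Y. Zhu, Modular invariance of characters of vertex operator algebras, *J. Amer. Math. Soc.* **9** (1996).
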